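# Markov field properties of stochastic heat equations with multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the solution of the stochastic heat equation with space-time white noise and arbitrary Lipschitz coefficients is a germ Markov field: its values inside and outside a space-time region are conditionally independent given its germ on the boundary. This was previously known for additive noise. Here the diffusion coefficient may depend on the solution and may vanish, and the region may be unbounded. In particular, the KPZ equation defines a Markov field. The result follows from an inequality, valid in every dimension, which bounds the conditional mutual information across a separating set by that of the noise. The proof is an induction over time in which Granger noncausality holds up to a controlled error. We also determine the Bessel and Riesz noises that yield Markov solutions, a question left open by Balan and Kim.

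## 1. Introduction

A random field is Markov if the two sides of a boundary are conditionally independent given the values of the field arbitrarily close to it. This is the continuum counterpart of the global Markov property of graphical models. For Gaussian fields it amounts to locality of the reproducing kernel Hilbert space (Pitt, 1971; Künsch, 1979), and for linear equations it can be inherited from the driving noise (Kusuoka, 1979). A general account is given by Rozanov (1982).

For nonlinear equations, locality does not suffice. The Markov property can fail for nonlinear elliptic equations (Donati-Martin and Nualart, 1994) and for boundary value problems on an interval (Alabert et al., 1995). For time-periodic parabolic equations with additive white noise it holds only in the linear case (Nualart and Pardoux, 1994). The main positive result is also due to Nualart and Pardoux (1994), who used Girsanov's theorem to prove the germ Markov property for the initial value problem

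$$\partial_tu=\tfrac12\Delta u+b(u)+\sigma(u)\dot W$$

in one space dimension with *constant* $\sigma$. Later work has treated linear wave equations (Dalang and Hou, 1997), the linear heat equation with coloured noise (Balan and Kim, 2008), and the dynamics of the linear heat equation in the space variable (Assing and Bichard, 2013). There are related results for systems of diffusions that interact through their drifts (Lacker et al., 2021; Boeken and Mooij, 2026). To the best of our knowledge, the case of non-constant $\sigma$ has remained open, even for $\sigma(u)=u$. A change of measure cannot remove $\sigma$. Lattice approximations are Markov, but conditional independence is not preserved under weak limits.

In this paper we settle the problem for all Lipschitz $b$ and $\sigma$, on the line or on an interval, and for arbitrary regions. For coloured noise in any dimension, we show that the solution is Markov whenever the noise and initial condition are, provided that $\sigma$ does not vanish.

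The approach comes from graphical models for time series. Eichler (2012, Section 4.1) proves conditional independence of whole trajectories in a system with feedback by induction over time. At each step the new values fall into two groups, and the unobserved past on either side is Granger-noncausal for the group belonging to the other side. The heat equation has no next time step and propagates with infinite speed, so these relations are not available exactly. We recover them approximately by observing the solution through an auxiliary noise whose level grows rapidly in time. The information inequality used at each step is familiar from two-way communication and secret key agreement (Hekstra and Willems, 1989; Ahlswede and Csiszár, 1993; Maurer, 1993). The link between information and causal prediction error goes back to Duncan (1970).

Section 2 states the main results, and Section 3 gives examples. Section 4 presents the two propositions on which the results rest, and Section 5 discusses the scope of the method. The proofs are collected in the appendices.

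## 2. Stochastic heat equations as Markov fields

Let $E=\mathbb R^d$, or let $E=[0,1]$ and $d=1$. Fix $T<\infty$ and put $Q=[0,T)\times E$, with points $z=(t,x)$, $z'=(t',x')$ and the Euclidean metric. Open sets and boundaries are relative to $Q$, whereas $O^\circ$ denotes the interior of $O$ in $\mathbb R^{1+d}$. All $\sigma$-algebras are completed, and $\|\cdot\|_2$ is the norm of $L^2(\mathbb P)$. We consider

$$\partial_tu=\tfrac12\Delta u+b(z,u)+\sigma(z,u)\dot W,\qquad u(0,\cdot)=u_0,\tag{2.1}$$

under the following conditions.

**(L)** The functions $b,\sigma:Q\times\mathbb R\to\mathbb R$ are Borel and Lipschitz in the second argument, uniformly in $z$. The functions $b(\cdot,0)$ and $\sigma(\cdot,0)$ are bounded.

**(N)** $W$ is a centred Gaussian noise with

$$\mathbb E\,W(\psi)^2=\int dt\int\Gamma(dy)\int\psi(t,x)\psi(t,x+y)\,dx=\int dt\int|\hat\psi(t,\xi)|^2\mu(d\xi),$$

where $\Gamma$ and $\mu$ are non-negative tempered measures and $\int(1+|\xi|^2)^{-1}\mu(d\xi)<\infty$. *White noise* is the case $d=1$, $\Gamma=\delta_0$. If $E=[0,1]$, the noise is white and we impose homogeneous Dirichlet or Neumann conditions.

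**(U)** The field $u_0$ is independent of $W$ and continuous in mean square, and $\|u_0(x)\|_2\le Ce^{c|x|}$ for some $c\ge0$.

In place of (U) we also admit the narrow wedge, for which we set $c=0$.

**(U′)** $E=\mathbb R$, the noise is white, $b=0$, $\sigma(z,y)=y$, and $u_0=\delta_0$.

Let $p(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}1_{\{t>0\}}$, and let $G$ be the Green function on $Q$, so that $G(z,z')=p(z-z')$ if $E=\mathbb R^d$. We abbreviate $b(z',u(z'))$ to $b(u)$, and likewise for $\sigma$. Then (2.1) means that, for $t>0$,

$$u(z)=\int_E G(z,(0,y))u_0(y)\,dy+\int_QG(z,z')b(u)\,dz'+\int_QG(z,z')\sigma(u)\,W(dz').\tag{2.2}$$

This equation has an adapted solution, continuous in mean square on $\{t>0\}$, with

$$\|u(z)\|_2\le Ce^{c|x|}\ \text{ under (U)},\qquad\|u(z)\|_2\le Cp(z)\ \text{ under (U′)}.\tag{2.3}$$

The solution is a function of $(u_0,W)$ and is pathwise unique in the class (2.3). Under (U), these facts follow from the Picard iteration of Walsh (1986) and Dalang (1999), run with the weight $e^{-c|x|}$. In that case also $u(t,x)\to u_0(x)$ in mean square as $t\downarrow0$, at interior points of $E$. For (U′), see Bertini and Cancrini (1995) and Chen and Dalang (2015).

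To an open set $O\subseteq Q$ we attach three $\sigma$-algebras:

- $\mathscr U(O)$ is generated by $u(z)$, $z\in O^\circ$;
- $\mathscr W(O)$ is generated by $W(\psi)$, $\psi\in C_c^\infty(O^\circ)$, and, under (U), by $u_0(x)$, $(0,x)\in O$;
- $\mathscr X(O)=\mathscr U(O)\vee\mathscr W(O)$.

A *separating cover* is a pair of open sets with $D_1\cup D_2=Q$ and $\operatorname{dist}(Q\setminus D_1,Q\setminus D_2)>0$. Its *separator* is $S=D_1\cap D_2$. For an increasing family of $\sigma$-algebras $\mathscr F(O)$ and any set $A$, the germ $\sigma$-algebra is $\mathscr F_+(A)=\bigcap_{\varepsilon>0}\mathscr F(A^\varepsilon)$, where $A^\varepsilon$ is the open $\varepsilon$-neighbourhood of $A$.

**Definition 2.1 (Markov properties).** The family $\mathscr F$ is

(i) *globally Markov* if $\mathscr F(D_1)\perp\!\!\!\perp\mathscr F(D_2)\mid\mathscr F(S)$ for every separating cover;

(ii) *germ Markov* if $\mathscr F_+(A)\perp\!\!\!\perp\mathscr F_+(Q\setminus A)\mid\mathscr F_+(\partial A)$ for every $A\subseteq Q$;

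(iii) *locally germ Markov* if the relation in (ii) holds for every relatively compact open $A$.

We apply the same terms to $u$ when they hold for $\mathscr U$.

Each property implies the next. To pass from (i) to (ii), note that $A^\varepsilon$ and $(Q\setminus A)^\varepsilon$ form a separating cover. Its separator is $(\partial A)^\varepsilon$ because $Q$ is convex, and reverse martingale convergence applies as $\varepsilon\downarrow0$.

We measure failure of conditional independence by the conditional mutual information $I(\mathscr A;\mathscr B\mid\mathscr C)$, recalled in Appendix A. Our first result says that solving the equation creates no conditional dependence across a separator.

**Theorem 2.2.** *Assume (L), (N), and either (U) or (U′). Then, for every separating cover,*

$$I\big(\mathscr X(D_1);\mathscr X(D_2)\mid\mathscr X(S)\big)\le I\big(\mathscr W(D_1);\mathscr W(D_2)\mid\mathscr W(S)\big).$$

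The noise can be removed from this statement in two situations.

**Theorem 2.3.** *In the setting of Theorem 2.2, suppose that $\mathscr W$ is globally Markov and that one of the following holds:*

*(a) the noise is white;*

*(b) $\sigma(z,u(z))\ne0$ almost surely, for almost every $z$.*

*Then $u$ is globally Markov, and hence germ Markov.*

White noise has independent restrictions to $D_1\setminus S$, $S$ and $D_2\setminus S$, so it is globally Markov. This gives the result announced in the introduction.

**Corollary 2.4.** *For white noise and deterministic $u_0$ as in (U) or (U′), the solution of (2.1) is globally Markov and germ Markov under the sole condition (L).*

If $u$ is globally Markov for every finite $T$, then it is globally Markov on $[0,\infty)\times E$. Indeed, $\mathscr U(O\cap\{t<T\})$ increases to $\mathscr U(O)$, and martingale convergence applies.

## 3. Examples

### 3.1. The KPZ equation

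The Cole–Hopf solution of $\partial_th=\frac12\partial_x^2h+\frac12(\partial_xh)^2+\dot W$ on the line is $h=\log u$, where $u$ solves (2.1) with white noise, $b=0$ and $\sigma(z,y)=y$. Since $u$ is strictly positive (Mueller, 1991; Moreno Flores, 2014), the fields $h$ and $u$ generate the same $\sigma$-algebras.

**Corollary 3.1.** *The KPZ height function is globally Markov and germ Markov for each of the following initial conditions: a continuous function bounded above by $C(1+|x|)$, the narrow wedge, or a two-sided Brownian motion independent of $W$.*

Only the Brownian case needs comment. Let $O_1,O_2$ be the traces of a separating cover on $\{t=0\}$. Mark the midpoint of each component of $O_1\cap O_2$ that has one endpoint outside $O_1$ and the other outside $O_2$. The marks are locally finite, and they cut the line into closed intervals, each contained in $O_1$ or in $O_2$. Given its values at the marks, Brownian motion has independent restrictions to these intervals. By weak union, its restrictions to $O_1$ and $O_2$ are independent given its restriction to $O_1\cap O_2$. Hence $\mathscr W$ is globally Markov and Theorem 2.3 applies.

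For instance, the histories of the interface on $\{x<0\}$ and $\{x>0\}$ are conditionally independent given its history on $\{|x|<\varepsilon\}$, for every $\varepsilon>0$.

### 3.2. Reaction–diffusion equations

Let $E=[0,1]$, and let $u_0$ be deterministic, continuous and compatible with the boundary conditions. Suppose that $b$ and $\sigma$ are locally Lipschitz functions of $u$ alone and that the solution does not explode. An example is the Allen–Cahn drift $b(y)=y-y^3$ with Lipschitz $\sigma$ (Cerrai, 2003).

Let $u_n$ solve the equation with the coefficients frozen outside $[-n,n]$. Then $u_n=u$ on $Q$ with probability tending to one, so the laws converge in total variation. Such limits preserve conditional independence (Lauritzen, 2024). Thus Corollary 2.4 extends to these equations.

### 3.3. Bessel and Riesz noise

Let $E=\mathbb R^d$ and $\mu(d\xi)=(\kappa+|\xi|^2)^{-\alpha/2}d\xi$ with $\alpha>\max(0,d-2)$. Bessel noise has $\kappa=1$, and Riesz noise has $\kappa=0$ and $\alpha<d$. Balan and Kim (2008) proved the local germ Markov property of the linear equation for Bessel noise with $\alpha\in2\mathbb N$ and for Riesz noise with $\alpha\in4\mathbb N$. They posed the other orders as an open problem.

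**Proposition 3.2.** *For Bessel or Riesz noise, the following are equivalent:*

*(i) $\alpha$ is an even integer;*

*(ii) $u$ is globally Markov whenever (L) and (U) hold, $u_0$ is deterministic, and $\sigma$ has no zeros;*

*(iii) the solution with $b=0$, $\sigma=1$, $u_0=0$ is locally germ Markov.*

In particular, the hypothesis on $\mathscr W$ in Theorem 2.3 cannot be omitted.

## 4. Global Markov properties from Granger noncausality

Fix a separating cover. To prove Theorem 2.2, we start from the $\sigma$-algebras $\mathscr W(D_1)$, $\mathscr W(D_2)$ and $\mathscr W(S)$. We then add the values of $u$ on $S$ to the conditioning in the order of time.

### 4.1. The induction over time

Suppose that $\mathscr A_1\perp\!\!\!\perp\mathscr A_2\mid\mathscr P$ and that a new observation $Y$ satisfies the noncausality relation $Y\perp\!\!\!\perp\mathscr A_2\mid\mathscr A_1\vee\mathscr P$. Contraction and weak union then give $\mathscr A_1\perp\!\!\!\perp\mathscr A_2\mid\mathscr P\vee Y$. This is the mechanism behind the induction of Eichler (2012). Its quantitative form is

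$$I(\mathscr A_1;\mathscr A_2\mid\mathscr P\vee Y)\le I(\mathscr A_1;\mathscr A_2\mid\mathscr P)+I(Y;\mathscr A_2\mid\mathscr A_1\vee\mathscr P),\tag{4.1}$$

in which the last term measures the Granger causality from $\mathscr A_2$ to $Y$.

We can estimate this term when the observations are noisy. Let $Z$ be a measurable field with $\mathbb E\int_SZ^2\,dz<\infty$. Let $N$ be an isonormal Gaussian process on $L^2(S)$, independent of $(\mathscr A_1,\mathscr A_2,Z)$, and put

$$Y(f)=\int_SfZ\,dz+N(f),\qquad f\in L^2(S).\tag{4.2}$$

Let $\mathscr Y(t)$ be generated by those $Y(f)$ for which $f$ vanishes outside $\{t'<t\}$.

**Proposition 4.1.** *Let $\mathscr C\subseteq\mathscr A_1\cap\mathscr A_2$. For every Borel partition $S=S_1\cup S_2$,*

$$I\big(\mathscr A_1;\mathscr A_2\mid\mathscr C\vee\mathscr Y(T)\big)\le I(\mathscr A_1;\mathscr A_2\mid\mathscr C)+\frac12\sum_{i=1}^2\int_{S_i}\mathbb E\operatorname{Var}\big(Z(z)\mid\mathscr A_i\vee\mathscr Y(t)\big)\,dz.$$

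It therefore suffices that each point of the separator is well predicted from one of the two sides.

### 4.2. Prediction from one side

For $\lambda\ge1$ we choose the noise level

$$\omega_\lambda(z)=\exp\{(\lambda+|x|)t+(c+1)|x|-\lambda(T+1)\}.\tag{4.3}$$

We write $Y_\lambda$ and $\mathscr Y_\lambda(t)$ for the observations (4.2) with $Z=u/\omega_\lambda$ and with $N$ independent of $(u_0,W)$. By (2.3), $\mathbb E\int_SZ^2\,dz<\infty$.

As $\lambda\to\infty$, the level $\omega_\lambda$ tends to zero locally uniformly, so the observations eventually reveal $u$ on $S$. At the same time, past observations become far more accurate than present ones. This makes the prediction error small even relative to $\omega_\lambda$.

Fix $\delta\in(0,1]$ with $\delta\le\operatorname{dist}(Q\setminus D_1,Q\setminus D_2)$. Put $\rho_i(z)=\min\{\delta,\operatorname{dist}(z,Q\setminus D_i)\}$ and $q=3d+2$.

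**Proposition 4.2.** *There are constants $C$ and $\lambda_0$ such that, for $\lambda\ge\lambda_0$, $i=1,2$, and $z\in D_i$ with $t>0$,*

$$\mathbb E\operatorname{Var}\big(u(z)\mid\mathscr W(D_i)\vee\mathscr Y_\lambda(t)\big)\le C\,\omega_\lambda(z)^2\,(\lambda+|x|)^{-2d}\,\rho_i(z)^{-2q}.$$

At every point, one of $\rho_1$ and $\rho_2$ is at least $\delta/2$. The error term in Proposition 4.1 is thus $O(\lambda^{-d})$, and Theorem 2.2 is obtained by letting $\lambda\to\infty$.

## 5. Discussion

We have derived the Markov property from mean square estimates, without comparing the law of the solution with a reference measure. This is why neither smoothness nor non-degeneracy of $\sigma$ is needed for white noise.

*The role of time.* Time orders the observations in Proposition 4.1, and it supplies a damping factor $e^{-\lambda(t-t')}$ in the proof of Proposition 4.2. Neither is available for elliptic or time-periodic problems. This agrees with the negative results quoted in the introduction.

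*Unbounded regions.* For stationary time series, Eichler (2012) uses a conditional mixing assumption to remove the conditioning on the remote past. Exhausting an unbounded separator by bounded ones would raise a similar difficulty at spatial infinity. The term $|x|t$ in (4.3) avoids this, because it makes the error integrable over the whole separator.

Two questions remain. First, we do not treat coefficients such as $\sigma(y)=\sqrt y$, which describes super-Brownian motion. Second, we do not identify the germ $\sigma$-algebra. For the linear equation, Assing and Bichard (2013) showed that $(u,\partial_xu)$ is a Markov process in $x$, and it would be useful to have an equally explicit state for the KPZ equation.

## Appendix A. Conditional independence and information

The $\sigma$-algebras in this paper are countably generated up to null sets. Inside $I$, a random element stands for the $\sigma$-algebra it generates. For a finite partition $\mathfrak a$, let $H(\mathfrak a\mid\mathscr C)=-\sum_{a\in\mathfrak a}\mathbb E[\mathbb P(a\mid\mathscr C)\log\mathbb P(a\mid\mathscr C)]$. Then

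$$I(\mathscr A;\mathscr B\mid\mathscr C)=\sup\big\{H(\mathfrak a\mid\mathscr C)+H(\mathfrak b\mid\mathscr C)-H(\mathfrak a\vee\mathfrak b\mid\mathscr C)\big\},$$

where the supremum is over finite partitions $\mathfrak a\subseteq\mathscr A$ and $\mathfrak b\subseteq\mathscr B$. We use the following standard properties (Wyner, 1978; Gray, 2011).

**(MI1)** $I$ is non-negative, and it is symmetric and increasing in its first two arguments. It vanishes if and only if $\mathscr A\perp\!\!\!\perp\mathscr B\mid\mathscr C$.

**(MI2)** $I(\mathscr A\vee\mathscr D;\mathscr B\mid\mathscr C)=I(\mathscr D;\mathscr B\mid\mathscr C)+I(\mathscr A;\mathscr B\mid\mathscr C\vee\mathscr D)$.

**(MI3)** If $Y$ takes values in a Polish space and $\nu$ is a $\mathscr C$-measurable random probability measure on that space, then $I(Y;\mathscr B\mid\mathscr C)\le\mathbb E\,\mathrm{KL}\big(\mathbb P(Y\in\cdot\mid\mathscr B\vee\mathscr C)\,\|\,\nu\big)$. Here $\mathrm{KL}$ denotes relative entropy.

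Inequality (4.1) follows by expanding $I(\mathscr A_1\vee Y;\mathscr A_2\mid\mathscr P)$ by (MI2) in both orders.

**Lemma A.1.** *Let $\mathscr N$ be independent of $\mathscr A\vee\mathscr B\vee\mathscr G$, and let $\mathscr G_\lambda\subseteq\mathscr G\vee\mathscr N$. Suppose that $\mathbb E(\zeta\mid\mathscr G_\lambda)\to\zeta$ in $L^2$ for every $\zeta\in L^2(\mathscr G)$. Then*

$$I(\mathscr A;\mathscr B\mid\mathscr G)\le\liminf_{\lambda\to\infty}I(\mathscr A;\mathscr B\mid\mathscr G_\lambda).$$

*Proof.* For $a\in\mathscr A\vee\mathscr B$, independence gives $\mathbb P(a\mid\mathscr G\vee\mathscr N)=\mathbb P(a\mid\mathscr G)$. Hence

$$\mathbb P(a\mid\mathscr G_\lambda)=\mathbb E\big(\mathbb P(a\mid\mathscr G)\mid\mathscr G_\lambda\big)\to\mathbb P(a\mid\mathscr G)\quad\text{in }L^2.$$

Since $s\log s$ is continuous on $[0,1]$, the conditional entropies of fixed finite partitions converge. Taking the supremum proves the claim. ∎

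## Appendix B. The local form of the equation

Stochastic integrals refer to the filtration generated by $u_0$, all of $N$, and the past of $W$. Fields are jointly measurable. We take measurable versions of integrals that depend on a parameter, and we identify adapted integrands with predictable ones that agree with them $dz\otimes\mathbb P$-almost everywhere.

For $f\ge0$, extended by zero outside its domain, put

$$[f]^2=\int dt\int\Gamma(dy)\int f(t,x)f(t,x+y)\,dx.$$

This is increasing in $f$, and $[f]\le C_K\|f\|_{L^2}$ if $f$ is supported in a compact set $K$. The Itô isometry and the Cauchy–Schwarz inequality give, for adapted $Z$,

$$\Big\|\int Z\,dW\Big\|_2\le\big[\,\|Z(\cdot)\|_2\big].\tag{B.1}$$

**Lemma B.1.** *Let $O$ be open and $\mathscr H$ a $\sigma$-algebra. Let $H$ be an adapted field with $\|H(\cdot)\|_2$ locally bounded on $O^\circ$, such that $\int\psi H\,dW$ is $\mathscr H$-measurable for all $\psi\in C_c^\infty(O^\circ)$. Let $Z$ be an adapted field that vanishes outside $O$ and has $\mathscr H$-measurable values. If $[\,\|ZH\|_2]<\infty$, then $\int ZH\,dW$ is $\mathscr H$-measurable.*

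*Proof.* We approximate $Z$ three times. In each case the integrals converge by (B.1) and dominated convergence.

By truncation, we may assume that $Z$ is bounded and has compact support in $O^\circ$. Next we mollify $Z$ with kernels that average over the past only. The resulting fields are uniformly bounded, adapted and $\mathscr H$-measurable, and they converge in $dz\otimes\mathbb P$-measure. So we may also assume that $Z$ is Lipschitz in $z$ with a deterministic constant.

Such a field is a uniform limit of finite sums $\sum_jZ(z_j)\psi_j$. Here the functions $\psi_j\in C_c^\infty(O^\circ)$ come from a fine partition of unity, and $z_j$ is close to the support of $\psi_j$ and precedes it in time. Finally, $\int Z(z_j)\psi_jH\,dW=Z(z_j)\int\psi_jH\,dW$ is $\mathscr H$-measurable. ∎

The next lemma applies the usual compactly supported parametrix to (2.2). It expresses $u(z)$ through a small backward neighbourhood of $z$.

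**Lemma B.2.** *Let $z\in Q$ with $t>0$, and let $0<r\le1/4$. There are functions $g$ and $\varphi$ on $Q$, jointly measurable in $(z,r,z')$ and vanishing outside $\{z':t'<t,\ |z-z'|\le r\}$, such that*

$$|g(z')|\le2p(z-z'),\qquad|\varphi(z')|\le Cr^{-q}(t-t')^d,\tag{B.2}$$

*with $C$ depending only on $d$, and*

$$u(z)=J(z)+\int\varphi u\,dz'+\int g\,b(u)\,dz'+\int g\,\sigma(u)\,dW.\tag{B.3}$$

*Here $J(z)=\int g(0,y)u_0(y)\,dy$, which is read as $g(0,0)$ under (U′).*

*Proof.* Choose a smooth $\chi:\mathbb R^{1+d}\to[0,1]$ that is even in $x$, supported in the unit ball, and equal to one near the origin. Let $\mathcal L=\partial_t-\frac12\Delta$ and $\varphi_1=\mathcal L((1-\chi)p)$. This function is smooth, is supported in the unit ball, and vanishes for $t\le0$. By Taylor's theorem, $|\varphi_1(t,x)|\le C|t|^d$. Put

$$g_r(t,x)=\chi(t/r^2,x/r)\,p(t,x),\qquad\varphi_r(t,x)=r^{-d-2}\varphi_1(t/r^2,x/r).$$

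Both are supported in the ball of radius $r$, and $|\varphi_r(t,x)|\le Cr^{-q}|t|^d$. Moreover, $\mathcal Lg_r=\delta_0-\varphi_r$. Space-time convolution with $p$ yields

$$p=g_r+\varphi_r*p.\tag{B.4}$$

If $E=\mathbb R^d$, set $g(z')=g_r(z-z')$ and $\varphi(z')=\varphi_r(z-z')$. If $E=[0,1]$, define for a kernel $k$

$$k^E(z,z')=\sum_{n\in\mathbb Z}\{k(t-t',x-x'+2n)\mp k(t-t',x+x'+2n)\},$$

with the minus sign for Dirichlet conditions. Then $G=p^E$, and we set $g=g_r^E(z,\cdot)$ and $\varphi=\varphi_r^E(z,\cdot)$. In each of these two sums at most two terms are non-zero, and their spatial arguments have modulus at least $|x-x'|$. This gives the support property and (B.2).

In both cases (B.4) implies

$$G(z,z'')=g(z'')+\int_Q\varphi(z')G(z',z'')\,dz'.$$

On the interval we have used that $G(z',z'')$ extends to a 2-periodic function of $x'$, which is odd or even according to the boundary conditions. Insert this identity into (2.2) and interchange the integrals. The stochastic Fubini theorem applies because $\int|\varphi(z')|\,\big[\,|G(z',\cdot)|\,\|\sigma(u)\|_2\big]\,dz'<\infty$ by (2.3). By (2.2) at $z'$, the terms containing $\varphi$ add up to $\int\varphi u\,dz'$. ∎

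## Appendix C. Proofs

**Proof of Proposition 4.1.** Let $t_k=kT2^{-n}$. List the blocks $S_i\cap\{t_k\le t<t_{k+1}\}$ as $R_1,R_2,\dots$, in lexicographic order of $(k,i)$. Let $Y_j$ be the sequence of values of $Y$ on an orthonormal basis of $L^2(R_j)$, and put $\mathscr P_j=\mathscr C\vee Y_1\vee\dots\vee Y_j$.

Suppose that $R_j$ has index $(k,1)$, and let $\hat Z(z)=\mathbb E(Z(z)\mid\mathscr A_1\vee\mathscr Y(t_k))$ for $z\in R_j$. Then $\hat Z$ is measurable with respect to $\mathscr A_1\vee\mathscr P_{j-1}$. The restriction of $N$ to $R_j$ is independent of $(\mathscr A_1,\mathscr A_2,Z,\mathscr P_{j-1})$. Given these, the coordinates of $Y_j$ are therefore independent normal variables of variance one, whose means are the coordinates of $Z$. Let $\nu$ be the corresponding law with $\hat Z$ in place of $Z$. By (MI1) and (MI3),

$$I(Y_j;\mathscr A_2\mid\mathscr A_1\vee\mathscr P_{j-1})\le I(Y_j;\mathscr A_2\vee Z\mid\mathscr A_1\vee\mathscr P_{j-1})\le\tfrac12\,\mathbb E\int_{R_j}(Z-\hat Z)^2\,dz.$$

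Hence (4.1) gives

$$I(\mathscr A_1;\mathscr A_2\mid\mathscr P_j)\le I(\mathscr A_1;\mathscr A_2\mid\mathscr P_{j-1})+\tfrac12\int_{R_j}\mathbb E\operatorname{Var}\big(Z(z)\mid\mathscr A_1\vee\mathscr Y(t_k)\big)\,dz.$$

For blocks of index $(k,2)$ we exchange the two sides. Induction over $j$ proves the assertion with $\mathscr Y(t)$ replaced by $\mathscr Y(\tau_n(t))$, where $\tau_n(t)$ is the last grid point not exceeding $t$.

As $n\to\infty$, the $\sigma$-algebras $\mathscr Y(\tau_n(t))$ increase to $\mathscr Y(t)$, because $f\mapsto Y(f)$ is continuous in $L^2$. The integrands converge by the martingale convergence theorem and are dominated by $\mathbb EZ(z)^2$. ∎

**Proof of Proposition 4.2.** Write $D=D_i$, $\rho=\rho_i$ and $\omega=\omega_\lambda$. Constants denoted by $C$ do not depend on $\lambda$ or $z$. For $z\in D$ with $t>0$, apply Lemma B.2 with $r=\rho(z)/4$ and denote the kernels by $g_z$ and $\varphi_z$. They vanish outside

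$$B_z=\{z'\in Q:t'<t,\ |z-z'|\le\rho(z)/4\}.$$

For $z'\in B_z$ we have $\rho(z')\ge\frac34\rho(z)$, so $B_z\subseteq D$. If $B_z$ meets $D\setminus S$, then it meets the complement of the other set of the cover. Hence

$$B_z\not\subseteq S\quad\Longrightarrow\quad\rho(z)\ge3\delta/4.\tag{C.1}$$

Put $m(z)=\omega(z)(\lambda+|x|)^{-d}\rho(z)^{-q}$. For $z'\in B_z$ we have $\lambda+|x'|\ge\frac12(\lambda+|x|)$ and

$$(\lambda+|x'|)t'-(\lambda+|x|)t\le T-(\lambda+|x|)(t-t').$$

Consequently,

$$\omega(z')\le C\omega(z)e^{-(\lambda+|x|)(t-t')},\qquad m(z')\le Cm(z)e^{-\lambda(t-t')}.\tag{C.2}$$

We call an adapted field $v$ on $D\cap\{t>0\}$ a *predictor* if each $v(z)$ is measurable with respect to $\mathscr W(D)\vee\mathscr Y_\lambda(t)$ and

$$K(v)=\sup_z\|v(z)-u(z)\|_2/m(z)<\infty.$$

Conditional expectation minimizes the mean square error. It thus suffices to find, for all large $\lambda$, a predictor with $K(v)\le C$.

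*Step 1: a predictor exists.* We have $m(z)\ge a_\lambda e^{c|x|}\rho(z)^{-q}$ for some $a_\lambda>0$, and $\rho\le1$. Under (U), the field $v_0=0$ is therefore a predictor by (2.3).

Under (U′), take

$$v_0(z)=p(z)+\int_Dp(z-z')p(z')\,W(dz'),$$

which is $\mathscr W(D)$-measurable by Lemma B.1. Then

$$u(z)-v_0(z)=\int_Qp(z-z')(u-p)(z')\,W(dz')+\int_{Q\setminus D}p(z-z')p(z')\,W(dz').$$

By (2.3) and the identity $p^2*p^2=\frac12\sqrt{\pi t}\,p^2$, we have $\|(u-p)(z')\|_2^2\le C(t')^{-1/2}$. So the first integral has variance at most $C\int_0^t(t-t')^{-1/2}(t')^{-1/2}dt'\le C$. In the second integral $p(z-z')\le C/\rho(z)$, because $p(s,y)\le C/(\sqrt s+|y|)$. Since $\int_Qp^2<\infty$, its variance is at most $C\rho(z)^{-2}$. Hence $K(v_0)<\infty$.

*Step 2: improving a predictor.* For a predictor $v$, define

$$\Phi v(z)=J(z)+Y_\lambda(1_S\,\omega\varphi_z)+\int_{D\setminus S}\varphi_zv\,dz'+\int g_z\,b(v)\,dz'+\int g_z\,\sigma(v)\,dW.$$

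This field is adapted. Since $B_z\subseteq D\cap\{t'<t\}$, every term is measurable with respect to $\mathscr W(D)\vee\mathscr Y_\lambda(t)$. For the last term this follows from Lemma B.1 with $H=1$. Subtracting (B.3) gives $\Phi v(z)-u(z)=e_0+e_1+e_2+e_3$, where

$$e_0=N(1_S\,\omega\varphi_z),\qquad e_1=\int_{D\setminus S}\varphi_z(v-u)\,dz',$$

$$e_2=\int g_z\big(b(v)-b(u)\big)\,dz',\qquad e_3=\int g_z\big(\sigma(v)-\sigma(u)\big)\,dW.$$

By (B.2) and (C.2),

$$\|e_0\|_2^2\le C\omega(z)^2\rho(z)^{-2q}\int_0^\infty s^{2d}e^{-2(\lambda+|x|)s}\,ds\le Cm(z)^2.$$

By (C.1), the term $e_1$ vanishes unless $\rho(z)\ge3\delta/4$, in which case $|\varphi_z|\le C$. Using (C.2), condition (L) and $\int p(s,y)\,dy=1$, we obtain

$$\|e_1\|_2+\|e_2\|_2\le CK(v)m(z)\int_0^\infty e^{-\lambda s}ds=CK(v)m(z)/\lambda.$$

Finally, (B.1), (B.2) and (C.2) give

$$\|e_3\|_2^2\le CK(v)^2m(z)^2\,\big[e^{-\lambda s}p(s,y)\big]^2=CK(v)^2m(z)^2\int\frac{\mu(d\xi)}{2\lambda+|\xi|^2}.$$

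The last integral tends to zero as $\lambda\to\infty$, by (N) and dominated convergence.

Thus there are $C_0$ and $\lambda_0$ such that, for $\lambda\ge\lambda_0$, the field $\Phi v$ is a predictor with

$$K(\Phi v)\le C_0+\tfrac12K(v).$$

It follows that $K(\Phi^nv_0)\le3C_0$ for large $n$. ∎

**Proof of Theorem 2.2.** Put $\mathscr A_i=\mathscr W(D_i)$, $\mathscr C=\mathscr W(S)$, $\mathscr G=\mathscr X(S)$ and $\mathscr G_\lambda=\mathscr C\vee\mathscr Y_\lambda(T)$. Let $S_1=\{z\in S:\rho_1(z)\ge\delta/2\}$ and $S_2=S\setminus S_1$. By the triangle inequality, $\rho_2\ge\delta/2$ on $S_2$. Propositions 4.1 and 4.2 yield

$$I(\mathscr A_1;\mathscr A_2\mid\mathscr G_\lambda)\le I(\mathscr A_1;\mathscr A_2\mid\mathscr C)+C\int_Q(\lambda+|x|)^{-2d}dz\le I(\mathscr A_1;\mathscr A_2\mid\mathscr C)+C\lambda^{-d}.\tag{C.3}$$

We now check the hypotheses of Lemma A.1, with $\mathscr N$ generated by $N$. Clearly $\mathscr G_\lambda\subseteq\mathscr G\vee\mathscr N$. For $f\in C_c^\infty(S^\circ)$,

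$$Y_\lambda(f\omega_\lambda)=\int fu\,dz+N(f\omega_\lambda)\longrightarrow\int fu\,dz\quad\text{in }L^2.$$

By mean square continuity, these limits generate $\mathscr U(S)$. Hence the variables $1_aF(\int f_1u,\dots,\int f_ku)$, with $a\in\mathscr C$ and $F$ bounded and continuous, span a dense subspace of $L^2(\mathscr G)$. Each of them is an $L^2$-limit of $\mathscr G_\lambda$-measurable variables. Therefore $\mathbb E(\zeta\mid\mathscr G_\lambda)\to\zeta$ for all $\zeta\in L^2(\mathscr G)$. Lemma A.1 and (C.3) give

$$I(\mathscr A_1;\mathscr A_2\mid\mathscr G)\le I(\mathscr A_1;\mathscr A_2\mid\mathscr C).\tag{C.4}$$

It remains to include the solution on the two sides. For $z\in D_i^\circ$, the independence of $\mathscr N$ and Proposition 4.2 show that

$$\mathbb E\operatorname{Var}(u(z)\mid\mathscr A_i\vee\mathscr G)=\mathbb E\operatorname{Var}(u(z)\mid\mathscr A_i\vee\mathscr G\vee\mathscr N)\le C\omega_\lambda(z)^2\rho_i(z)^{-2q}.$$

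The right side tends to zero as $\lambda\to\infty$. So $\mathscr X(D_i)=\mathscr A_i\vee\mathscr G$. By (MI2), the left side of (C.4) equals $I(\mathscr X(D_1);\mathscr X(D_2)\mid\mathscr X(S))$. ∎

**Proof of Theorem 2.3.** Let $O$ be open and $\psi\in C_c^\infty(O^\circ)$. The weak form of (2.2) reads

$$\int\psi\,\sigma(u)\,dW=-\int u\,(\partial_t\psi+\tfrac12\Delta\psi)\,dz-\int\psi\,b(u)\,dz,$$

so the left side is $\mathscr U(O)$-measurable. Put $\theta(z)=1\{\sigma(z,u(z))\ne0\}$. Apply Lemma B.1 with $H=\sigma(u)$ and $Z=\psi\theta/\sigma(u)$, where $0/0=0$. It shows that

$$\int\psi\theta\,dW\quad\text{is }\mathscr U(O)\text{-measurable}.\tag{C.5}$$

Under (U), the values $u_0(x)$ with $(0,x)\in O$ are also $\mathscr U(O)$-measurable, by continuity in mean square.

In case (b), $\theta=1$ almost everywhere. Hence $\mathscr X(O)=\mathscr U(O)$, and Theorem 2.2 gives the result.

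In case (a), let $\tilde W$ be an independent white noise on $Q$, add its past to the filtration, and define

$$W'(f)=\int f\theta\,dW+\int f(1-\theta)\,d\tilde W.$$

By Lévy's characterization, $W'$ is a white noise in the enlarged filtration. In particular it is independent of $u_0$, so $(u_0,W')$ has the same law as $(u_0,W)$. Since $\theta\sigma(u)=\sigma(u)$, the field $u$ is the solution of (2.2) driven by $W'$. Let $\mathscr W'$ be the family of $\sigma$-algebras defined by $(u_0,W')$. Theorem 2.2 gives

$$\mathscr U(D_1)\perp\!\!\!\perp\mathscr U(D_2)\mid\mathscr U(S)\vee\mathscr W'(S).$$

Let $\tilde{\mathscr W}$ be generated by $\tilde W$. By (C.5), and by Lemma B.1 applied to $\tilde W$,

$$\mathscr U(S)\subseteq\mathscr U(S)\vee\mathscr W'(S)\subseteq\mathscr U(S)\vee\tilde{\mathscr W}.$$

As $\tilde W$ is independent of $u$, a bounded functional of $u$ has the same conditional expectation given each of these three $\sigma$-algebras. Therefore $\mathscr U(D_1)\perp\!\!\!\perp\mathscr U(D_2)\mid\mathscr U(S)$. ∎

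**Proof of Proposition 3.2.** The Gaussian steps follow the method of Pitt (1971) and Künsch (1979). Put $P(\xi)=(\kappa+|\xi|^2)^{\alpha/2}$. Let $V$ be the Sobolev space $H^{\alpha/2}(\mathbb R^d)$ if $\kappa=1$, and its homogeneous version if $\kappa=0$, with squared norm $\int|\hat f|^2P\,d\xi$.

Let $\mathcal H(O)$ be the closed linear span of $W(\psi)$, $\psi\in C_c^\infty(O^\circ)$, and let $\mathcal H=\mathcal H(Q)$. The relation $\mathbb E[\zeta W(\psi)]=\int F_\zeta\psi\,dz$ defines a map $\zeta\mapsto F_\zeta$. Up to a constant factor, it is an isometry from $\mathcal H$ onto $\mathcal K=L^2((0,T);V)$. Moreover, $\zeta\perp\mathcal H(O)$ if and only if $F_\zeta=0$ almost everywhere on $O$.

*(i) implies (ii).* Let $\alpha=2k$. Then $V=H^k$ or $V=\{f\in L^{2d/(d-2k)}:\nabla^kf\in L^2\}$. In either case the inner product is a finite sum of terms $c_\gamma\int\partial^\gamma f\,\partial^\gamma f'\,dx$.

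Take a separating cover and $\zeta\in\mathcal H(D_1)$ orthogonal to $\mathcal H(S)$. Then $F=F_\zeta$ vanishes on $S$. The function $F'=1_{D_2}F$ vanishes on $D_1$ and equals $F$ on $D_2$. As these open sets cover $Q$, its spatial derivatives up to order $k$ are $1_{D_2}\partial^\gamma F$. Thus $F'\in\mathcal K$ and $\langle F,F'\rangle_{\mathcal K}=\|F'\|_{\mathcal K}^2$.

On the other hand, $F'$ represents a variable orthogonal to $\mathcal H(D_1)$, so $\langle F,F'\rangle_{\mathcal K}=0$. Hence $F'=0$, that is, $\zeta\perp\mathcal H(D_2)$. For Gaussian spaces, this says that $\mathscr W$ is globally Markov. Theorem 2.3(b) now gives (ii).

*(ii) implies (iii).* This is a special case, by the remark after Definition 2.1.

*(iii) implies (i).* For $f\in C_c^\infty(Q^\circ)$, let $\zeta_f\in\mathcal H$ be the variable represented by $\mathcal Lf$, where $\mathcal L=\partial_t-\frac12\Delta$. Then

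$$\mathbb E[\zeta_fu(z)]=(p*\mathcal Lf)(z)=f(z).\tag{C.6}$$

Let $f_1$ and $f_2$ have disjoint supports. Choose a relatively compact open set $A$ that contains the support of $f_1$ and whose closure misses the support of $f_2$. Let $\mathcal H_1$ and $\mathcal H_2$ be the closed spans of the values of $u$ on $A$ and on $Q\setminus A$. Their sum is dense in $\mathcal H$, by the weak form of the equation.

Let $\mathcal H_0$ be the intersection over $\varepsilon>0$ of the closed spans of the values of $u$ on $(\partial A)^\varepsilon$. Conditional expectation given $\mathscr U_+(\partial A)$ acts on $\mathcal H$ as the orthogonal projection $\Pi$ onto $\mathcal H_0$. By (iii), we have the orthogonal decomposition

$$\mathcal H=\mathcal H_0\oplus\overline{(1-\Pi)\mathcal H_1}\oplus\overline{(1-\Pi)\mathcal H_2}.$$

By (C.6), $\zeta_{f_1}$ is orthogonal to $\mathcal H_0$ and $\mathcal H_2$, so it lies in the second summand. Likewise $\zeta_{f_2}$ lies in the third. Hence $\langle\mathcal Lf_1,\mathcal Lf_2\rangle_{\mathcal K}=0$.

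Now take $f_j(t,x)=a(t)\psi_j(x)$, where $a\in C_c^\infty(0,T)$ is not identically zero. Since $\int aa'\,dt=0$, we obtain constants $c_1,c_2>0$ such that

$$\int(c_1+c_2|\xi|^4)P(\xi)\,\hat\psi_1(\xi)\overline{\hat\psi_2(\xi)}\,d\xi=0$$

whenever $\psi_1$ and $\psi_2$ have disjoint supports. Thus $(c_1+c_2|\xi|^4)P(\xi)$ is the Fourier transform of a distribution supported at the origin, and so it is a polynomial. It follows that $s\mapsto(\kappa+s^2)^{\alpha/2}$ is a rational function on $\mathbb R$. This forces $\alpha$ to be an even integer. ∎
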